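\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand\dem{\noindent\textbf{Proof: }}
\newcommand\Def{\noindent\textbf{Definition: }}
\newcommand\rem{\noindent\textbf{Remark: }}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\W{\mathcal{W}}
\newcommand\U{\mathcal{U}}
\newcommand\wt[1]{\langle #1\rangle}
\newcommand\im{\operatorname{Im}}
\newcommand\re{\operatorname{Re}}

\title{Almost periodicity in time for the Korteweg--de Vries equation with finitely differentiable quasi-periodic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\textbf{Abstract:} Deift conjectured that solutions of the KdV equation with almost periodic initial data are almost periodic in time. This is false in general, and known for small analytic quasi-periodic data with a diophantine frequency. We prove it for finitely differentiable data with a diophantine frequency, in a neighbourhood of zero or of any smooth periodic function. Almost periodicity holds in a $C^k$ topology on the torus, with an explicit loss of derivatives that does not depend on $k$, and the solution is given by an absolutely convergent theta series of infinite genus. The proof also covers limit-periodic data with a polynomial rate of approximation, and some data with infinitely many independent frequencies.

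\section{Introduction}

The subject of this paper is the Cauchy problem
\begin{equation}\label{kdv}
\partial_tu-6u\,\partial_xu+\partial_x^3u=0,\qquad u(x,0)=V(x),\qquad (x,t)\in\R^2,
\end{equation}
where $V$ is real and uniformly almost periodic. By a theorem of Chapouto, Killip and Vi\c{s}an \cite{CKV}, it has at most one bounded solution in the sense of distributions. The main example is a quasi-periodic function $V(x)=f(x\omega)$, where $f$ is defined on $\T^d=\R^d/2\pi\Z^d$ and $\omega\in\R^d$ is diophantine:
\begin{equation}\label{dc}
\forall m\in\Z^d\setminus\{0\},\qquad |m\cdot\omega|\geq\kappa|m|^{-\tau}.
\end{equation}

\noindent Deift \cite{D1,D2} conjectured that the solution of \eqref{kdv} exists for all times and is almost periodic in $t$. The conjecture
\begin{itemize}
\item holds for smooth periodic data (McKean and Trubowitz \cite{MT1});
\item holds for limit-periodic data whose periodic approximations converge faster than exponentially in the period (Egorova \cite{Eg});
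\item holds for quasi-periodic data if $\omega$ is diophantine and $f$ is small and \textit{analytic} (Damanik and Goldstein \cite{DG} for global existence, Binder, Damanik, Goldstein and Luki\'c \cite{BDGL} for almost periodicity; see \cite{FLLZ,LL} for other integrable equations);
\item holds for reflectionless data under hypotheses on the spectrum of $-\partial_x^2+V$ (\cite{BDGL,EVY}; see also \cite{DLS});
\item fails in general \cite{CKV}, even for smooth limit-periodic data \cite{LP}.
\end{itemize}

\noindent Some hypothesis is therefore necessary, and one may ask whether analyticity is. To our knowledge, the conjecture has remained open for small finitely differentiable $f$, and for small $C^\infty$ functions too. For discrete Schr\"odinger operators with small $C^k$ potentials, polynomial decay of the gaps and homogeneity of the spectrum are known \cite{CW,CLW,CGH}, and Deift's conjecture is one of the motivations given in \cite{CLW}. The spectral criteria above, however, say nothing about the differentiability of the solution as a function on $\T^d$. We will prove the following.

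\begin{thm}\label{qp}
Let $\omega$ satisfy \eqref{dc}. Let $k_0$ be the least integer greater than $2\tau+\frac d2$, and let $D_0=2\tau+\frac{3d}2+2$. Let $f_0\in C^\infty(\T^d,\R)$ depend only on the first coordinate (for instance $f_0=0$). There exists $\epsilon_*>0$ such that if $f\in C^k(\T^d,\R)$ with $k>D_0$ and $\|f-f_0\|_{C^{k_0}}\leq\epsilon_*$, then \eqref{kdv} with $V(x)=f(x\omega)$ has a global solution
$$u(x,t)=F(x\omega,t),$$
and $t\mapsto F(\cdot,t)$ is almost periodic with values in $C^{k'}(\T^d)$ for every integer $k'$ with $0\leq k'<k-D_0$.
\end{thm}

\noindent The solution is classical if $k>D_0+3$. Since $\epsilon_*$ does not depend on $k$, smooth data give solutions which are almost periodic in $C^\infty(\T^d)$, so all their Sobolev norms stay bounded. There is no restriction on the size of $f_0$: the theorem applies to quasi-periodic perturbations of any cnoidal wave. We do not claim that $D_0$ is optimal.

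\bigskip
\noindent The proof uses very little about the group of frequencies, and it gives two further classes of data.

\begin{thm}\label{lp}
In each of the following cases, \eqref{kdv} has a global solution which is uniformly almost periodic on $\R^2$ and has an absolutely convergent Fourier series.
\begin{enumerate}
\item $V=\sum_{n\geq0}V_n$, where $V_n$ is real with period $2\pi p_n$, each integer $p_n\geq 1$ divides $p_{n+1}$, $V_0$ is $C^\infty$, and
$$\sum_{n\geq1}p_n^7\,\|V_n\|_{C^7}\leq\epsilon_*$$
for some $\epsilon_*>0$ depending on $V_0$ and $(p_n)$.
\item $V(x)=\sum_{i\geq1}a_i\cos(\omega_ix+\varphi_i)$, where $(\omega_i)$ belongs to a set of full product measure in $[1,2]^{\mathbb N}$, and $|a_i|\leq\epsilon_*e^{-5i^2}$ for some $\epsilon_*>0$ depending on $(\omega_i)$.
\end{enumerate}
\end{thm}

\noindent The starting point is the method by which Chavaudret \cite{C}, following Zehnder \cite{Z}, extended Eliasson's reducibility theorem \cite{El} to differentiable cocycles. One approaches the cocycle by analytic ones on shrinking strips, and feeds the difference between two consecutive approximations into an analytic KAM step. Section 2 contains a KAM step suited to our purpose. In Section 3 we iterate it in this way, to show that the Lyapunov exponent vanishes on the spectrum and is polynomially small in the gaps.

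\bigskip
\noindent Section 4 turns this estimate into bounds on the theta functions of finite-gap approximations of $V$, uniformly in the genus. The difficulty is that the gap labels are dense, so that small gaps accumulate at the edges of large ones. This does not happen in the periodic theory of theta functions of infinite genus \cite{MT2}. We use two lower bounds for the period matrix: a triangular one for real vectors, and a linear one for integer vectors. In Section 5 we let the genus go to infinity in the Its--Matveev formula. Finite-gap approximation itself is classical in this subject (see \cite{Eg,SY}).

\subsection{Definitions and assumptions}

We fix a countable subgroup $\Gamma\neq\{0\}$ of $\R$ and an even subadditive function $\ell:\Gamma\to[0,\infty)$ with $\ell(0)=0$ and $\ell(\xi)\geq1$ for $\xi\neq0$. (General Fourier lengths were used in reducibility theory by Wang and You \cite{WY}.) We also fix $\beta\geq1$ and set
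$$\Psi(N)=\exp\big[(\log(N+e^\beta))^\beta\big],\qquad \wt\xi=\Psi(\ell(\xi)).$$

\noindent\textbf{Assumption:} There exist $0<\kappa\leq1$ and $\tau,d>0$ such that
\begin{equation}\label{ass}
\forall\xi\in\Gamma\setminus\{0\},\ \ \kappa\wt\xi^{-\tau}\leq|\xi|\leq\kappa^{-1}\ell(\xi);
\qquad\forall p>d,\ \ \sum_{\xi\in\Gamma}\wt\xi^{-p}<\infty .
\end{equation}

\noindent For Theorem \ref{qp} one takes $\ell(m\cdot\omega)=|m|=\sum|m_i|$ and $\beta=1$, so that $\Psi(N)=N+e$. A value $\beta>1$ is needed only for the second part of Theorem \ref{lp}. The function $\log\Psi$ is positive and concave, and $(a+b)^\beta\leq(1+\eta)a^\beta+C_\eta b^\beta$ for $a,b\ge0$. Hence, for all $\eta>0$,
\begin{equation}\label{psi}
N\leq\Psi(N),\quad\Psi(M+N)\leq\Psi(M)\Psi(N),\quad\Psi(MN)\leq\Psi(N)^{1+\eta}\Psi(M)^{C_\eta}.
\end{equation}

\noindent\textbf{Notations:} For a scalar or matrix function $F(x)=\sum_{\xi\in\Gamma}\hat F(\xi)e^{i\xi x}$ and $s,r\geq0$, let
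$$\|F\|_s=\sum_\xi\|\hat F(\xi)\|\wt\xi^s,\qquad |F|_r=\sum_\xi\|\hat F(\xi)\|e^{r\ell(\xi)} .$$
Both norms are submultiplicative. The first measures differentiability and defines a Banach space $\W^s$; the second measures analyticity. Let
$$J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad X_+=\begin{pmatrix}0&1\\0&0\end{pmatrix}.$$
For $A\in sl(2,\R)$, $\nu(A)$ is the operator norm of the symmetric part of $A$.

\bigskip
\Def Let $A:\R\to sl(2,\R)$ be almost periodic. The \textit{Lyapunov exponent} $L(A)$ is the almost sure growth rate, over the hull of $A$, of the fundamental solution of $y'=Ay$. The \textit{rotation number} is $\rho(A)=\lim_{x\to+\infty}x^{-1}\arg y(x)$, for any real solution $y\neq0$. A bounded map $B:\R\to SL(2,\R)$ \textit{conjugates} $A$ to $\tilde A$ if $B'=AB-B\tilde A$.

\bigskip
\Def Let $V$ be real and almost periodic. We denote by $S$ the spectrum of $-\partial_x^2+V$ on $L^2(\R)$ and set $E_0=\min S$. We write $L(E)$ and $\rho(E)$ for the invariants of the system satisfied by $y=(\psi',\psi)$ when $-\psi''+V\psi=E\psi$. The function $L$ is defined for complex $E$ too. A \textit{gap} is a bounded component of $\R\setminus S$. Its \textit{label} is the value of $2\rho$ on it, and its \textit{height} is the supremum of $L$ on it.

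For $v$ in the hull of $V$ and $z$ in the upper half-plane $\C_+$, the \textit{Weyl functions} are $m_\pm(z)=\pm\psi_\pm'(0)/\psi_\pm(0)$, where $\psi_\pm$ is the solution which is square integrable at $\pm\infty$. They are Herglotz functions, whose measures we denote by $\mu_\pm$. The Green function at the origin is $G=-1/(m_++m_-)$. One says that $v$ is \textit{reflectionless} on a set if $m_+(E+i0)=-\overline{m_-(E+i0)}$ for almost every $E$ in that set.

\bigskip
\rem We will use the following known facts, where $\mathbb E$ is the average over the hull.
\begin{itemize}
\item[(S1)] \cite{JM} The function $q=-i\,\mathbb Em_+=-i\,\mathbb Em_-$ is holomorphic on $\C_+$, and injective since $\re q'>0$. One has $\im q=L>0$, and $q(z)-\sqrt z$ is bounded. The function $\re q$ is positive and extends continuously to $\R$, where it equals $\rho$.
\item[(S2)] \cite{JM,AS,CS} $L$ is subharmonic on $\C$, with $\Delta L=2\,d\rho$, and the support of $d\rho$ is $S$. In particular, labels are positive and distinct. For $E\geq E_0$, Sturm comparison gives $|\rho(E)^2-E|\leq\sup|V|$.
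\item[(S3)] \cite{J} If the system at energy $E$ has an exponential dichotomy, then $E\notin S$.
\item[(S4)] \cite{K1} If $L=0$ on $S$, then almost every $v$ in the hull is reflectionless on $S$, with $\im m_\pm(E+i0)>0$ for almost every $E\in S$.
\end{itemize}

\section{A lemma on analytic systems}

We first put a constant matrix in a form adapted to the size $\delta$ of the small divisors.

\begin{lem}\label{const}
Let $A\in sl(2,\R)$ and $\delta>0$. There exists $P\in SL(2,\R)$ such that $\tilde A=P^{-1}AP$ is of one of the types
$$\text{(e) }\tilde A=aJ,\ |a|\geq\delta;\qquad\text{(h) }\tilde A=\operatorname{diag}(a,-a),\ a\geq\delta;\qquad\text{(p) }\|\tilde A\|\leq\delta,$$
and such that $\|P\|^2\leq1+2\nu(A)/\delta$ and $\|P\|^2\nu(\tilde A)\leq5\nu(A)$.
\end{lem}

\dem Write $\nu=\nu(A)$. After a rotation, $A$ has zero diagonal and off-diagonal entries $a_1,a_2$ with $|a_1|\geq|a_2|$ and $|a_1+a_2|=2\nu$. Let $m=|a_1a_2|^{1/2}$, so that $|a_2|\leq m\leq|a_1|\leq m+2\nu$. A diagonal $P$ with $\|P\|^2=\lambda\geq1$ replaces $(a_1,a_2)$ by $(a_1/\lambda,\lambda a_2)$.

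If $m\geq\delta$, take $\lambda=|a_1|/m\leq1+2\nu/\delta$. If $a_1a_2<0$, the result is $\pm mJ$. Otherwise it is symmetric, a rotation makes it diagonal, and $\lambda\nu(\tilde A)=|a_1|\leq2\nu$.

If $m<\delta$, take $\lambda=\max(1,|a_1|/\delta)\leq1+2\nu/\delta$. Both new entries are at most $\delta$ in modulus, and each has moved by at most $\delta(\lambda-1)\leq2\nu$. Thus $\nu(\tilde A)\leq\min(3\nu,\delta)$, which gives $\lambda\nu(\tilde A)\leq5\nu$. $\Box$

\bigskip
\noindent The next proposition is the inductive step. The non-resonant terms are removed all at once, as in \cite{HY}, and the resonance is removed by a rotation, as in \cite{MP,El}.

\begin{prop}\label{step}
There exist absolute constants $0<c_1\leq\frac1{10}$ and $C_1\geq1$ with the following property. Let $N\geq1$, $r\geq1/N$, $\delta>0$, and assume that
\begin{itemize}
\item $|\xi|\geq10\delta$ for all $\xi\in\Gamma$ with $0<\ell(\xi)\leq2N$,
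\item $A$ is of type (e) or (p),
\item $F$ has values in $sl(2,\R)$ and $|F|_r\leq c_1\delta$.
\end{itemize}
Then there exist $\zeta\in\Gamma$ with $\ell(\zeta)\leq N$, and $Y$ with values in $sl(2,\R)$ and $|Y|_r\leq1$, such that $Z(x)=e^{Y(x)}e^{\zeta xJ/2}$ conjugates $A+F$ to $A_++F_+$, where
\begin{enumerate}
\item $A_+$ is constant and $\nu(A_+)\leq\nu(A)+C_1|F|_r$,
\item $|F_+|_{1/N}\leq C_1e^{-Nr}|F|_r$,
\item $|Z^{-1}XZ|_{r'}\leq C_1|X|_{r'}$ for all $X$ and all $0\leq r'\leq1/N$.
\end{enumerate}
\end{prop}

\dem Let $\mathcal DX=X'-[A,X]$. We define a space $\mathcal N$ of non-resonant terms.

In case (p), $\mathcal N$ is spanned by the traceless Fourier modes with $0<\ell(\xi)\leq N$, and $\zeta=0$. For these modes $|\xi|\geq10\delta$, while $\|\operatorname{ad}A\|\leq2\delta$.

In case (e), fix a basis $J,\Sigma_+,\Sigma_-=\overline{\Sigma_+}$ of $sl(2,\C)$ with $[J,\Sigma_\pm]=\pm2i\Sigma_\pm$. The functions $Je^{i\xi x}$ and $\Sigma_\pm e^{i\xi x}$ are eigenvectors of $\mathcal D$, with eigenvalues $i\xi$ and $i(\xi\mp2a)$. Let $\mathcal N$ be spanned by those with $\ell(\xi)\leq N$ whose eigenvalue has modulus at least $\delta$. At most one $\zeta$ with $\ell(\zeta)\leq N$ satisfies $|\zeta-2a|<\delta$. If there is one, the modes with $\ell(\xi)\leq N$ which are left out of $\mathcal N$ are $J$ and $\Sigma_\pm e^{\pm i\zeta x}$. If there is none, only $J$ is left out, and we set $\zeta=0$.

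In both cases the coordinate projection $\Pi$ onto $\mathcal N$ and the inverse of $\mathcal D$ on $\mathcal N$ preserve real functions. For the norm $|\cdot|_r$ they are bounded by $C$ and $C/\delta$, where $C$ is absolute.

Let $H\in\mathcal N$ be real and $Y=\mathcal D^{-1}H$. Since $\mathcal D$ is a derivation, $e^Y$ conjugates $A+F$ to $A+\tilde F$ with
$$\tilde F=e^{-Y}Fe^Y-e^{-Y}\mathcal D(e^Y)=e^{-Y}Fe^Y-\int_0^1e^{-tY}He^{tY}dt .$$
The equation $\Pi\tilde F=0$ reads
$$H=\Pi\Big(e^{-Y}Fe^Y-\int_0^1(e^{-tY}He^{tY}-H)\,dt\Big).$$
The right-hand side equals $\Pi F$ at $H=0$. On the ball $|H|_r\leq2C|F|_r$ one has $|Y|_r\leq2C^2c_1$, and the right-hand side has Lipschitz constant $O(c_1)$. For $c_1$ small there is thus a solution in this ball, and $|\tilde F|_r=O(|F|_r)$.

Now conjugate by $R=e^{\zeta xJ/2}$. This replaces $A$ by $A-\zeta J/2$, and $R^{-1}\Sigma_\pm R=e^{\mp i\zeta x}\Sigma_\pm$. The modes of $\tilde F$ with $\ell(\xi)\leq N$ become constant, and we include them in $A_+$. This gives property 1. Property 3 holds because $r'\ell(\zeta)\leq1$. The remaining modes of $\tilde F$ have $|\cdot|_{1/N}$-norm at most $e^{1-Nr}|\tilde F|_r$, which gives property 2. $\Box$

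\section{The height of the gaps}

We begin with the numerical sequences of the scheme. Let
$$N_0=10,\quad\Psi_j=\Psi(N_j),\quad N_{j+1}=N_j(\log\Psi_j)^2,\quad\delta_j=\frac\kappa{10}\Psi(4N_{j+1})^{-\tau}.$$
Note that $N_{j+1}\geq4N_j$, and that by \eqref{ass},
\begin{equation}\label{sd}
0<\ell(\xi)\leq4N_{j+1}\ \Rightarrow\ |\xi|\geq10\delta_j .
\end{equation}
The analytic approximations of $F\in\W^s$ are the functions $F^j=\sum_{\ell(\xi)\leq N_j}\hat F(\xi)e^{i\xi x}$. Let
$$\epsilon_0=|F^0|_{1/N_0},\qquad\epsilon_{j+1}=e^{-(\log\Psi_j)^2}\epsilon_j+|F^{j+1}-F^j|_{1/N_{j+1}},\qquad\epsilon_j'=\epsilon_j+|F-F^j|_0 .$$

\begin{lem}\label{num}
As $j\to\infty$, $\Psi(4N_{j+1})=\Psi_j^{1+o(1)}$, and $M^j=\Psi_j^{o(1)}$ for every fixed $M\ge1$. For all $s\geq0$ and $\eta>0$,
$$\epsilon_j'\leq C_{s,\eta}\|F\|_s\Psi_j^{-s+\eta}.$$
\end{lem}

\dem The first assertion follows from \eqref{psi}, and the second from $N_{j+1}/N_j\to\infty$. The blocks $F^{j+1}-F^j$ have disjoint spectra, so $\epsilon_j\leq3\|F\|_0$ for all $j$. Therefore
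$$\epsilon_{j+1}\leq3\|F\|_0e^{-(\log\Psi_j)^2}+3\|F\|_s\Psi_j^{-s}\leq C_s\|F\|_s\Psi_j^{-s}.$$
Since $|F-F^j|_0\leq\|F\|_s\Psi_j^{-s}$, the last assertion follows from the first. $\Box$

\begin{thm}\label{kam}
Let $s_0>2\tau$ and $\Lambda\geq1$. There exists $\epsilon_*>0$ with the following property. Let $A\in sl(2,\R)$ with $\nu(A)\leq\Lambda$. Let $F\in\W^s$, $s\geq s_0$, have values in $sl(2,\R)$ and satisfy $\|F\|_{s_0}\leq\epsilon_*$. If $L(A+F)>0$, then
\begin{enumerate}
\item the system $A+F$ has an exponential dichotomy, and $\xi=2\rho(A+F)$ belongs to $\Gamma$;
\item if $\ell(\xi)>2N_0$, then $L(A+F)\leq C\|F\|_s\wt\xi^{-p}$ for every $p<s-\tau$, where $C$ depends on $s,p,\Lambda$ but not on $A$ or $F$.
\end{enumerate}
\end{thm}

\dem Let $M=C_1(5+C_1)$. Since $s_0>2\tau$, Lemma \ref{num} allows us to choose $\epsilon_*$ so that
\begin{equation}\label{small}
\forall j\geq0,\qquad(3\Lambda M^j/\delta_j)^2\,\epsilon_j'\leq c_1 .
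\end{equation}
We construct maps $B_j$ conjugating $A+F^j$ to $A_j+F_j$, with $A_j$ constant, together with $K_j\geq1$ and $\zeta_j\in\Gamma$, such that
\begin{itemize}
\item[(a)] $|B_j^{-1}XB_j|_r\leq K_j|X|_r$ for all $X$ and all $0\leq r\leq1/N_j$;
\item[(b)] $K_j\delta_j\leq\Lambda M^j$, \ $K_j\nu(A_j)\leq\Lambda M^j$ \ and \ $|F_j|_{1/N_j}\leq K_j\epsilon_j$;
\item[(c)] $\ell(\zeta_j)\leq2N_j$, and $\arg(B_j(x)y(x))-\arg y(x)-\zeta_jx/2$ is bounded for every continuous $y:\R\to\R^2\setminus\{0\}$.
\end{itemize}
The construction may stop after finitely many steps.

\bigskip
\noindent$\bullet$ \textit{First step:} Take $B_0=Id$, $A_0=A$, $F_0=F^0$, $K_0=1$ and $\zeta_0=0$.

\bigskip
\noindent$\bullet$ \textit{Induction step:} Lemma \ref{const}, applied to $A_j$ and $\delta_j$, gives $P_j$ and $\tilde A_j$. By (b), the number $\tilde K_j=\|P_j\|^2K_j$ satisfies
$$\tilde K_j\leq3\Lambda M^j/\delta_j,\qquad\tilde K_j\nu(\tilde A_j)\leq5\Lambda M^j .$$
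The map $B_jP_j$ conjugates the full system $A+F$ to $\tilde A_j+\Phi_j$, where by (a), (b) and \eqref{small},
\begin{equation}\label{full}
\sup\|\Phi_j\|\leq\tilde K_j\epsilon_j'\leq c_1\delta_j .
\end{equation}
If $\tilde A_j$ is of type (h), we stop. Otherwise we apply Proposition \ref{step} to $\tilde A_j+P_j^{-1}F_jP_j$, with $r=1/N_j$, $N=N_{j+1}$ and $\delta=\delta_j$. Its hypotheses hold by \eqref{sd} and the second inequality in \eqref{full}. We set
$$B_{j+1}=B_jP_jZ,\quad A_{j+1}=A_+,\quad K_{j+1}=C_1\tilde K_j,\quad\zeta_{j+1}=\zeta_j+\zeta,$$
$$F_{j+1}=F_++B_{j+1}^{-1}(F^{j+1}-F^j)B_{j+1}.$$
Property (a) is immediate. Property (c) holds because $P_j$ and $e^Y$ change arguments by a bounded amount. The bound on $F_{j+1}$ follows from the definition of $\epsilon_{j+1}$. Finally $K_{j+1}\delta_{j+1}\leq3C_1\Lambda M^j$, and by \eqref{small},
$$K_{j+1}\nu(A_{j+1})\leq C_1\big(5\Lambda M^j+C_1\tilde K_j^2\epsilon_j\big)\leq\Lambda M^{j+1}.$$

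\noindent$\bullet$ \textit{Conclusion:} At every step which is reached,
\begin{equation}\label{inv}
L(A+F)\leq\nu(\tilde A_j)+\sup\|\Phi_j\|,\qquad2\rho(A+F)=\zeta_j+2\rho(\tilde A_j+\Phi_j).
\end{equation}
If the construction never stops, then $L(A+F)\leq2\delta_j$ for all $j$, which we have excluded. So it stops at some $j_*$. Along the solutions of $y'=(\tilde A_{j_*}+\Phi_{j_*})y$ one has $(y_1^2-y_2^2)'\geq\delta_{j_*}\|y\|^2$. This gives an exponential dichotomy. It also shows that the cone $\{y_1^2\geq y_2^2\}$ is forward invariant, so the rotation number of this system is zero. Thus $\xi=\zeta_{j_*}$, which proves 1.

\bigskip
\noindent$\bullet$ \textit{Size of the exponent:} Choose $j$ with $2N_j<\ell(\xi)\leq2N_{j+1}$. By (c), $j<j_*$ and $0<\ell(\xi-\zeta_j)\leq4N_{j+1}$. By \eqref{sd} and \eqref{inv}, $|\rho(\tilde A_j+\Phi_j)|\geq5\delta_j$. In case (p) this number would be at most $2\delta_j$. So $\tilde A_j$ is of type (e) and $\nu(\tilde A_j)=0$. Hence
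$$L(A+F)\leq\tilde K_j\epsilon_j'\leq C\|F\|_s\Psi_j^{\tau-s+\eta}$$
for any $\eta>0$. Since $\wt\xi\leq\Psi_j^{1+o(1)}$, this proves 2. $\Box$

\begin{cor}\label{heights}
Let $s_0>2\tau$. Let $V_0$ be a real function of period $T$, with $2\pi/T\in\Gamma$, which is $C^\infty$ if $\beta=1$ and analytic if $\beta>1$. There exists $\epsilon_*>0$ such that every real $V\in\W^s$, $s\geq s_0$, with $\|V-V_0\|_{s_0}\leq\epsilon_*$ satisfies, for all $p<s-\tau$:
\begin{itemize}
\item[$(H_p)$] $L=0$ on $S$, all labels belong to $\Gamma$, and there is $C_0>0$ such that the gap with label $\xi$ has height at most $C_0\wt\xi^{-p}$.
\end{itemize}
\end{cor}

\dem Assume $\epsilon_*\leq1$. For $E>0$, the vector $(\psi',\sqrt E\psi)$ solves the system $\sqrt EJ+E^{-1/2}VX_+$. Since $\nu(\sqrt EJ)=0$, Theorem \ref{kam} applies uniformly for $E\geq E_1$, where $E_1$ depends on $V_0$ and $s_0$ but not on $V$. We take $E_1$ so large that $S\subset[-E_1,\infty)$.

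Let $E_*\in[-E_1,E_1]$. By Floquet's theorem, the system of $V_0$ at energy $E_*$ is conjugated to a constant $A$ by a map $B$ with $B(x+T)=\pm B(x)$. The function $B^{-1}X_+B$ is $T$-periodic and as regular as $V_0$, so it belongs to every $\W^s$. The map $B$ conjugates the system of $V$ at energy $E$ to
$$A+(V-V_0-E+E_*)B^{-1}X_+B,$$
and it shifts $2\rho$ by a fixed element of $\frac{2\pi}T\Z$. Theorem \ref{kam} applies to this system if $|E-E_*|$ and $\epsilon_*$ are small. By compactness, finitely many $E_*$ suffice.

Now (S3) shows that $L=0$ on $S$. Since $L>0$ in the gaps, Theorem \ref{kam} shows that all labels are in $\Gamma$, and gives the bound on the heights for all but finitely many labels. These are absorbed in $C_0$. $\Box$

\section{Theta functions of large genus}

In this section $V$ is a real almost periodic function satisfying $(H_p)$ for some $p>\tau+d+2$. We number its gaps $(E_j^-,E_j^+)$, $j\geq1$, so that $\ell(\xi_j)$ is non-decreasing, where $\xi_j$ is the label. The heights $h_j$ are bounded by the non-increasing sequence $H_j=C_0\wt{\xi_j}^{-p}$. Let
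$$S_g=[E_0,\infty)\setminus\bigcup_{j\leq g}(E_j^-,E_j^+).$$
If there are finitely many gaps, the limit $g\to\infty$ means that $g$ is their number. Constants may depend on $V$, but never on $g$.

For $j\leq g$, let $\varpi_j$ be the harmonic measure of $S_g\cap[E_j^+,\infty)$ in $\C\setminus S_g$. For $n\in\R^g$, the function $f_n=\sum n_j\varpi_j$ is constant on each band of $S_g$ and increases by $n_j$ across the $j$-th gap. Set
$$Q_g(n)=\pi\iint_{\C_+}|\nabla f_n|^2,\qquad\theta_g(\varphi)=\sum_{n\in\Z^g}e^{in\cdot\varphi-Q_g(n)}\quad(\varphi\in\T^g).$$
This is the Riemann theta function of the hyperelliptic curve of $S_g$, with $a$-cycles over the gaps. Indeed, the normalized holomorphic differentials are $\partial_z\varpi_j\,dz$ and their $b$-periods are purely imaginary. The curve is made of four half-planes, so Riemann's bilinear relation identifies $Q_g/\pi$ with the imaginary part of the period matrix.

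We recall the Its--Matveev formula and the description of finite-gap potentials by their Dirichlet data (\cite{IM}; see \cite[Chapter 3]{BBEIM} and \cite[Chapter 1]{GH}).

\begin{prop}\label{fg}
There exist $c_g\in\R$ and $U^g,W^g\in\R^g$ such that the function $\U_g=c_g-2(U^g\cdot\nabla)^2\log\theta_g$ has the following properties.
\begin{enumerate}
\item For every $\varphi\in\T^g$, $\U_g(\varphi+xU^g+tW^g)$ solves the KdV equation. Moreover $|\U_g-E_0|\leq\sum_{j\leq g}(E_j^+-E_j^-)$.
\item The potentials $\U_g(\varphi+xU^g)$ have spectrum $S_g$ and are reflectionless on it. They share a Lyapunov exponent $L_g$, which vanishes on $S_g$, and a rotation number $\rho_g$. On the $j$-th gap, $2\rho_g=U_j^g$.
\item Given $\lambda_j\in[E_j^-,E_j^+]$ and signs $\varsigma_j$, one can choose $\varphi$ so that the Green function at the origin is
\begin{equation}\label{green}
G_g(z)=\frac1{2\sqrt{E_0-z}}\prod_{j\leq g}\frac{z-\lambda_j}{\sqrt{(z-E_j^-)(z-E_j^+)}},
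\end{equation}
and so that each $\lambda_j$ lying in the open gap is a pole of $m_{\varsigma_j}$ and not of $m_{-\varsigma_j}$.
\end{enumerate}
\end{prop}

\noindent For $n\neq0$, let $j(n)$ be the largest index $j$ with $n_j\neq0$. Set
$$R_j=\frac\kappa2\Psi(2\ell(\xi_j))^{-\tau},\qquad b_j=\log\Big(1+\frac{\pi R_j}{2H_j}\Big)>0 .$$
By \eqref{psi}, for all $\eta>0$,
\begin{equation}\label{bj}
e^{-b_j}\leq H_j/R_j\leq C_\eta\wt{\xi_j}^{\tau-p+\eta}.
\end{equation}

\begin{lem}\label{period}
There exists $c>0$ such that, for all $g$,
\begin{enumerate}
\item $Q_g(n)\geq b_jn_j^2$ for all $n\in\R^g$ with $j(n)=j$;
\item $Q_g(n)\geq c\sum_j|n_j|$ for all $n\in\Z^g$.
\end{enumerate}
\end{lem}

\dem We use a length-area argument in the comb domain of Marchenko and Ostrovskii \cite{MO}.

\bigskip
\noindent$\bullet$ \textit{The comb:} The function $L$ is non-negative, upper semicontinuous, zero on $S$ and harmonic elsewhere. So it is continuous, and by (S1), $q$ extends to a continuous proper map on $\overline{\C_+}$. Let
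$$\mathcal C=\{\re q>0,\ \im q>0\}\setminus\bigcup_{j}\,[\xi_j/2,\ \xi_j/2+ih_j],$$
the union being over all gaps. This set is open and connected, and it meets $q(\C_+)$. It does not meet $q(\R)$, which contains the boundary of $q(\C_+)$. Hence $\mathcal C\subset q(\C_+)$. By conformal invariance, $\tilde f=f_n\circ q^{-1}$ satisfies
$$\pi\iint_{\mathcal C}|\nabla\tilde f|^2\leq Q_g(n).$$
If a point of $\mathcal C$ tends to a real number $\rho_*>0$ such that $2\rho_*$ is not a label, then its preimage tends to the unique $E\in S$ with $\rho(E)=\rho_*$.

\bigskip
\noindent$\bullet$ \textit{Arches:} For $0<r<R_j$, let $I_j(r)=[\xi_j/2-r,\xi_j/2+r]$. By \eqref{ass}, this interval contains neither $0$ nor any $\xi_i/2$ with $i<j$. The slits standing on it therefore have height at most $H_j$.

Let $\gamma_j(r)$ be the set of points of $\C_+$ at distance $r$ from the segment $[\xi_j/2,\xi_j/2+iH_j]$. It consists of two vertical segments of height $H_j$ joined by a half-circle. For all but countably many $r$, the endpoints of $I_j(r)$ carry no slit, and then $\gamma_j(r)\subset\mathcal C$. In that case the increment of $\tilde f$ along $\gamma_j(r)$ is
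$$T_j(r)=\sum_{i\leq g,\ \xi_i/2\in I_j(r)}n_i ,$$
and the Cauchy--Schwarz inequality gives
\begin{equation}\label{la}
\frac{T_j(r)^2}{2H_j+\pi r}\leq\int_{\gamma_j(r)}|\nabla\tilde f|^2 .
\end{equation}
If $j(n)=j$, then $T_j(r)=n_j$. Integrating \eqref{la} over $0<r<R_j$ and using the coarea formula, we get 1.

\bigskip
\noindent$\bullet$ \textit{Disjoint arches:} Let $\varrho_j=\alpha H_j$, where $0<\alpha\leq1$ is small. By \eqref{bj} we may assume that $\varrho_j<R_j$ for all $j$. Call $r\in(\varrho_j/2,\varrho_j)$ \textit{good for $j$} if neither endpoint of $I_j(r)$ lies in $\bigcup_{i>j}I_i(\varrho_i)$.

An index $i>j$ excludes a set of radii of measure at most $4\varrho_i$, and it excludes none unless $|\xi_i-\xi_j|\leq4\varrho_j$. Fix $\tau<\tau'<p$, and consider such indices with $M\leq\wt{\xi_i}<2M$. By \eqref{ass} and \eqref{psi}, their labels are at distance at least $C^{-1}M^{-\tau'}$ from one another and from $\xi_j$. So there are at most $8C\varrho_jM^{\tau'}$ of them. Summing over $M=1,2,4,\dots$, the excluded radii have measure at most
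$$32\,CC_0\,\alpha\varrho_j\sum_MM^{\tau'-p}.$$
We fix $\alpha$ so that this is at most $\varrho_j/4$. The good radii then have measure at least $\varrho_j/4$.

Let $i>j$, and let $r,r'$ be good for $j,i$ respectively. Then $I_i(r')$ is either disjoint from $I_j(r)$ or contained in its interior. Since $H_i\leq H_j$, in both cases $\gamma_i(r')$ and $\gamma_j(r)$ are disjoint. For each $j\leq g$, choose a good $r_j$ minimizing $|T_j(r)|$, and write $I_j=I_j(r_j)$, $T_j=T_j(r_j)$. Integrating \eqref{la} over the good radii and summing over $j$, we obtain
$$\frac{\pi\alpha}{4(2+\pi)}\sum_{j\leq g}T_j^2\leq Q_g(n).$$

The intervals $I_j$ are nested or disjoint, and $T_j=\sum_{I_i\subset I_j}n_i$. Hence $n_j=T_j-\sum T_i$, where the sum is over the maximal intervals $I_i$ strictly contained in $I_j$. Each $i$ occurs in this way for at most one $j$, so $\sum|n_j|\leq2\sum|T_j|$. If $n\in\Z^g$, then $|T_j|\leq T_j^2$, and 2 follows. $\Box$

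\bigskip
\noindent For $n\in\Z^g$, let $w(n)=\Psi\big(\sum_j|n_j|\ell(\xi_j)\big)$.

\begin{prop}\label{theta}
One has $\inf_g\min_{\T^g}\theta_g>0$. Moreover, for $0\leq\sigma<p-\tau-d$,
$$\sup_g\sum_{n\in\Z^g}e^{-Q_g(n)}w(n)^\sigma<\infty .$$
\end{prop}

\dem Completing squares, starting with $n_1$, we write
$$Q_g(n)=\sum_{j=1}^gv_j\,(n_j+y_j(n))^2,$$
where $y_j$ is a linear form in $n_{j+1},\dots,n_g$. Here $v_j$ is the minimum of $Q_g$ over real vectors with $j(n)=j$ and $n_j=1$. By Lemma \ref{period}, $v_j\geq b_j$.

Let $\vartheta_v(\phi)=\sum_{m\in\Z}e^{im\phi-vm^2}$. This is the density, with respect to $d\phi/2\pi$, of a centred Gaussian variable of variance $2v$ taken modulo $2\pi$. So $\min\vartheta_v$ is positive and non-decreasing in $v$. By Poisson summation,
\begin{equation}\label{shift}
\forall y\in\R,\qquad\sum_{m\in\Z}e^{-v(m+y)^2}\leq\vartheta_v(0).
\end{equation}

\noindent$\bullet$ \textit{Lower bound:} Let $Z_1,\dots,Z_g$ be independent centred Gaussian variables of variances $2v_j$. Define a random vector $X$ by $n\cdot X=\sum_j(n_j+y_j(n))Z_j$. Its characteristic function is $e^{-Q_g}$, so $\theta_g$ is the density of $X$ modulo $2\pi$. Now $X_j-Z_j$ depends only on $Z_1,\dots,Z_{j-1}$. Conditionally on these variables, $X_j$ modulo $2\pi$ has density at least $\min\vartheta_{b_j}$. Integrating successively in $Z_g,\dots,Z_1$, we get
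$$\theta_g\geq\prod_{j\geq1}\min\vartheta_{b_j}.$$
The product is positive, since $\sum e^{-b_j}<\infty$ by \eqref{bj} and \eqref{ass}.

\bigskip
\noindent$\bullet$ \textit{Upper bound:} Let $\eta>0$ be small and $b_j'=(1-\eta)b_j$, so that $\sum e^{-b_j'}<\infty$. Sum successively over $n_1,\dots,n_{j-1}$ using \eqref{shift}, and then over $n_j\neq0$. This gives
$$\sum_{j(n)=j}e^{-(1-\eta)Q_g(n)}\leq\big(\vartheta_{b_j'}(0)-1\big)\prod_{i<j}\vartheta_{b_i'}(0)\leq Ce^{-b_j'}.$$
If $j(n)=j$, then \eqref{psi} and the second part of Lemma \ref{period} give
$$w(n)^\sigma\leq\wt{\xi_j}^{\sigma(1+\eta)}\,\Psi\Big(\sum_i|n_i|\Big)^{\sigma C_\eta}\leq C\wt{\xi_j}^{\sigma(1+\eta)}e^{\eta Q_g(n)} .$$
The sum over $n\neq0$ is thus at most $C\sum_j\wt{\xi_j}^{\sigma(1+\eta)}e^{-b_j'}$. By \eqref{bj} and \eqref{ass}, this is finite for $\eta$ small. $\Box$

\bigskip
\noindent It remains to control the spatial frequencies. The comparison between the length and the height of a gap in the next proof is classical (see \cite{MO}).

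\begin{lem}\label{freq}
One has $\sum_j(E_j^+-E_j^-)<\infty$ and $0<U_j^g\leq C\ell(\xi_j)$. For each $j$, $U_j^g\to\xi_j$ as $g\to\infty$.
\end{lem}

\dem Let $y_\pm=(E_j^\pm-E_0)^{1/2}$. The functions
$$L(E_0+y^2)\qquad\text{and}\qquad\re\sqrt{(y-y_-)(y_+-y)}$$
are harmonic on $(\C\setminus\R)\cup(y_-,y_+)$, and both are $|\im y|+O(1)$. On the boundary the first is non-negative and the second vanishes. By the maximum principle the first dominates the second, and evaluating at the midpoint gives $y_+-y_-\leq2h_j$. By (S2), $y_+\leq C(1+\xi_j)$. So $E_j^+-E_j^-\leq C\wt{\xi_j}^{1-p}$, which is summable.

By Proposition \ref{fg}, the functions $\U_g$ are therefore uniformly bounded. Applying (S2) to $\rho$ and $\rho_g$, we get $0<U_j^g\leq\xi_j+C\leq C'\ell(\xi_j)$.

The function $L-L_g$ is bounded and continuous on $\C$, and harmonic off $S_g$. On $S_g$ it lies between $0$ and $\sup_{j>g}h_j$. Hence $L_g\to L$ uniformly, and by (S2), $d\rho_g\to d\rho$ vaguely. These measures are supported in $[E_0,\infty)$, and for $g\geq j$ they do not charge the $j$-th gap. So $\rho_g\to\rho$ on that gap. $\Box$

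\section{Application to the Korteweg--de Vries equation}

We first select an element of the hull which is determined by its Dirichlet data. The averaging argument is of the same kind as Kotani's in \cite{K2}.

\begin{lem}\label{hull}
If $L=0$ on $S$, then for almost every $v$ in the hull of $V$, the restrictions of $\mu_\pm$ to $S$ are absolutely continuous.
\end{lem}

\dem By (S1), $\mathbb E\mu_+=\pi^{-1}\rho(E)\,dE$. By (S4), for almost every $E\in S$ and almost every $v$, the limit $m_+(E+i0)$ exists and lies in $\C_+$. Let $\psi$ be the solution with $\psi(0)=1$ and $\psi'(0)=m_+(E+i0)$. Then $(\arg\psi)'(x)$ is the positive number $\im m_+(E+i0)$ associated with the translate $v(\cdot+x)$. The zeros of the real solution $\re\psi$ are the points where $\arg\psi\in\frac\pi2+\pi\Z$, so $x^{-1}\arg\psi(x)\to\rho(E)$. Birkhoff's theorem gives
$$\mathbb E\,\im m_+(E+i0)=\rho(E)\qquad\text{for almost every }E\in S.$$
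Thus $\mu_+$ and its absolutely continuous part give the same average mass to every bounded Borel subset of $S$. The argument for $\mu_-$ is the same. $\Box$

\bigskip
\noindent\textbf{Notations:} $\T^\infty$ is the product of one circle for each gap, and $n$ now ranges over finitely supported integer sequences. We write $\boldsymbol\xi=(\xi_j)_j$. We denote by $\mathcal A^\sigma$ the Banach algebra of functions $\sum a(n)e^{in\cdot\varphi}$ on $\T^\infty$ with $\sum|a(n)|w(n)^\sigma<\infty$. Since $w(mn)$ is subexponential in $m\in\Z$, its characters are the points of $\T^\infty$. So every element without zeros is invertible.

\begin{thm}\label{main}
Let $V$ be real and almost periodic, and assume $(H_p)$ for some $p>\tau+d+2$. There exist $c\in\R$, a real sequence $W=(W_j)$ and a positive function $\Theta\in\mathcal A^2$ such that
$$u(x,t)=c-2\partial_x^2\log\Theta(x\boldsymbol\xi+tW)$$
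is the bounded solution of \eqref{kdv}. Moreover, for all $0\leq\sigma<p-\tau-d-2$,
\begin{equation}\label{series}
u(x,t)=\sum_na(n)\,e^{i(n\cdot\boldsymbol\xi)x+i(n\cdot W)t},\qquad\sum_n|a(n)|\wt{n\cdot\boldsymbol\xi}^\sigma<\infty .
\end{equation}
In particular $t\mapsto u(\cdot,t)$ is almost periodic with values in $\W^\sigma$.
\end{thm}

\dem $\bullet$ \textit{Finite-gap approximations:} Choose $v$ in the hull satisfying (S4) and the conclusion of Lemma \ref{hull}. Its Green function $G$ has argument $\pi/2$ almost everywhere on $S$. It is positive below $E_0$ and increasing in each gap. The gaps have finite total length, so the exponential representation of Herglotz functions shows that $G$ is the product \eqref{green} taken over all gaps, for some $\lambda_j\in[E_j^-,E_j^+]$ (see \cite{Cr}).

If $\lambda_j$ is in the open gap, it is a pole of exactly one of $m_\pm$, because it is not an eigenvalue on the line. This defines a sign $\varsigma_j$. Therefore
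\begin{equation}\label{mu}
\mu_\pm=\frac{\mathbf 1_S(E)\,dE}{2\pi|G(E+i0)|}+\sum_{\lambda_j\notin S,\ \varsigma_j=\pm}\frac{\delta_{\lambda_j}}{G'(\lambda_j)} .
\end{equation}
Let $\varphi^g$ be given by Proposition \ref{fg} for the data $(\lambda_j,\varsigma_j)_{j\leq g}$, the signs being arbitrary at the edges. Set
$$\Theta_g=\theta_g(\varphi^g+\cdot),\qquad u_g(x,t)=\U_g(\varphi^g+xU^g+tW^g).$$

\noindent$\bullet$ \textit{Convergence on the torus:} The numbers $c_g$ are the means of the functions $\U_g$, so they are bounded. Pass to a subsequence along which $c_g$ tends to some $c$ and every Fourier coefficient of $\Theta_g$ converges. The sets $\{w\leq R\}$ are finite, and Proposition \ref{theta} holds for some exponent greater than $\sigma+2$. Hence $\Theta_g$ converges in $\mathcal A^{\sigma+2}$ to a function $\Theta$. By the same proposition $\Theta>0$, and so $1/\Theta_g\to1/\Theta$ in $\mathcal A^{\sigma+2}$.

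By Lemma \ref{freq}, $|n\cdot U^g|\leq Cw(n)$ and $n\cdot U^g\to n\cdot\boldsymbol\xi$. Thus $(U^g\cdot\nabla)^i\Theta_g\to(\boldsymbol\xi\cdot\nabla)^i\Theta$ in $\mathcal A^\sigma$ for $i=1,2$. It follows that
$$\U_g(\varphi^g+\cdot)\longrightarrow\U=c-2(\boldsymbol\xi\cdot\nabla)^2\log\Theta\qquad\text{in }\mathcal A^\sigma .$$
Let $a_g(n)$ and $a(n)$ be the Fourier coefficients of the two sides.

\bigskip
\noindent$\bullet$ \textit{Frequencies in time:} The KdV equation in Proposition \ref{fg} holds for every $\varphi$. Taking Fourier coefficients in $\varphi$, we get
$$(n\cdot W^g)\,a_g(n)=(n\cdot U^g)^3a_g(n)+3(n\cdot U^g)\,(a_g*a_g)(n).$$
Since $a_g\to a$ in $\ell^1$, the sequence $n\cdot W^g$ converges whenever $a(n)\neq0$. The set of $n$ for which it converges is a group, on which the limit is additive. As $\R$ is divisible, this limit extends to a homomorphism $n\mapsto n\cdot W$.

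Consequently $u_g$ converges to $u(x,t)=\U(x\boldsymbol\xi+tW)$, boundedly and locally uniformly on $\R^2$. So $u$ is a bounded solution of the KdV equation in the sense of distributions. It satisfies \eqref{series} because $\wt{n\cdot\boldsymbol\xi}\leq w(n)$.

\bigskip
\noindent$\bullet$ \textit{The initial value:} Let $\mu_\pm^g$ and $\tilde\mu_\pm$ be the measures associated with $u_g(\cdot,0)$ and $u(\cdot,0)$. Weyl functions are continuous under bounded, locally uniform convergence of the potential, so $\mu_\pm^g\to\tilde\mu_\pm$ vaguely. On the other hand,
$$\frac{G(z)}{G_g(z)}=\exp\int\frac{\chi_g(E)\,dE}{E-z},$$
where $|\chi_g|=\frac12$ on the gaps of index $j>g$ and $\chi_g=0$ elsewhere. By Lemma \ref{freq}, $\chi_g\to0$ in $L^1$ and $L^2$. This has three consequences:
\begin{itemize}
\item $G_g\to G$ on $\C_+$, so that $\tilde\mu_++\tilde\mu_-=\mu_++\mu_-$;
\item $G_g'(\lambda_j)\to G'(\lambda_j)$ for each $\lambda_j\notin S$;
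\item along a subsequence, $|G_g(E+i0)|\to|G(E+i0)|$ almost everywhere, since the Hilbert transform is bounded on $L^2$.
\end{itemize}
The measures $\mu_\pm^g$ are given by \eqref{mu} with $S_g$ and $G_g$ in place of $S$ and $G$. Since $S\subset S_g$, Fatou's lemma gives $\tilde\mu_\pm\geq\mu_\pm$. The sums being equal, $\tilde\mu_\pm=\mu_\pm$. By Marchenko's uniqueness theorem \cite{Ma}, the spectral measure of a half-line operator determines its potential. Hence $u(\cdot,0)=v$.

\bigskip
\noindent$\bullet$ \textit{From $v$ to $V$:} There are $x_i\in\R$ such that $v(\cdot+x_i)\to V$ uniformly, and we may assume that $x_i\boldsymbol\xi\to\varphi$ in $\T^\infty$. The solutions $u(x+x_i,t)$ converge uniformly to $\U(\varphi+x\boldsymbol\xi+tW)$, which therefore solves \eqref{kdv}. It has the required form, with $\Theta(\varphi+\cdot)$ in place of $\Theta$. It is the only bounded solution by \cite{CKV}. Finally, \eqref{series} shows that $t\mapsto u(\cdot,t)$ is a uniform limit of trigonometric polynomials with values in $\W^\sigma$. $\Box$

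\bigskip
\noindent Combining Corollary \ref{heights} with Theorem \ref{main}, we obtain the general form of our result.

\begin{cor}\label{gen}
Let $D=2\tau+d+2$, and let $s_0,V_0,\epsilon_*$ be as in Corollary \ref{heights}. Let $V\in\W^s$ be real, with $s\geq s_0$, $s>D$ and $\|V-V_0\|_{s_0}\leq\epsilon_*$. Then \eqref{kdv} has a global bounded solution. For all $0\leq\sigma<s-D$, it satisfies \eqref{series} and is almost periodic in time with values in $\W^\sigma$.
\end{cor}

\noindent If $s>D+3$, then $\partial_x^3u$ is continuous by \eqref{ass} and \eqref{series}. The equation then shows that $\partial_tu$ is continuous, so the solution is classical.

\bigskip
\noindent\textbf{Proof of Theorem \ref{qp}:} Take $\Gamma=\{m\cdot\omega,\ m\in\Z^d\}$, $\ell(m\cdot\omega)=|m|$ and $\beta=1$. Then \eqref{ass} holds, after decreasing $\kappa$ if necessary. By the Cauchy--Schwarz inequality, $C^k(\T^d)$ embeds in $\W^s$ for $s<k-\frac d2$. Also $\W^{k'}$ embeds in $C^{k'}(\T^d)$. Apply Corollary \ref{gen} with $V_0(x)=f_0(x\omega)$, with a fixed $s_0\in(2\tau,k_0-\frac d2)$, and with $s$ close to $k-\frac d2$. $\Box$

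\bigskip
\noindent\textbf{Proof of Theorem \ref{lp}:} $\bullet$ First case: Take $\Gamma=\bigcup p_n^{-1}\Z$ and $\beta=1$. For $\xi\neq0$, let
$$\ell(\xi)=|\xi|+\min\{p_n:\ p_n\xi\in\Z\}.$$
This length is subadditive, $|\xi|\geq1/\ell(\xi)$, and at most $2N^2+1$ frequencies have length at most $N$. So \eqref{ass} holds with $\tau=1$ and $d=2$, and $D=6$. Let $s=s_0=25/4$. On $p_n^{-1}\Z$ one has $\wt\xi\leq Cp_n(1+|\xi|)$, and the Cauchy--Schwarz inequality gives
$$\|V_n\|_s\leq Cp_n^{s+1/2}\|V_n\|_{C^7}\leq Cp_n^7\|V_n\|_{C^7}.$$
Thus Corollary \ref{gen} applies.

\bigskip
\noindent$\bullet$ Second case: Almost surely the $\omega_i$ are rationally independent. Let $\Gamma$ be the group they generate, let $\ell(\sum m_i\omega_i)=\sum2^i|m_i|$, and take $\beta=2$. At most $(N+1)^{\log_2N}\leq\Psi(N)^{3/2}$ frequencies have length at most $N$, so $\sum\wt\xi^{-2}<\infty$. For each $m\neq0$, the probability that $\xi=\sum m_i\omega_i$ satisfies $|\xi|<\kappa\wt\xi^{-2}$ is at most $2\kappa\wt\xi^{-2}$. Hence, almost surely, \eqref{ass} holds for some $\kappa$ with $\tau=d=2$, and $D=8$. Since $9(\log2)^2<5$, one has $\|V\|_9\leq C\epsilon_*$. Corollary \ref{gen} applies with $V_0=0$ and $s=s_0=9$. $\Box$

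\end{document}
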